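\documentclass{article}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}

\begin{document}
\title{A Kosterlitz--Thouless phase in four dimensions\\ and the bi-Laplacian Gaussian field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
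We study a finite range ferromagnet with circle valued spins on the even sublattice of $\Z^4$, the Villain model with ring exchange interaction. At every sufficiently low temperature, we prove that its phase converges to the bi-Laplacian Gaussian field and that its spins converge to the imaginary exponential of this field. The spin correlations have M\"obius covariant scaling limits, with an exponent that depends on the temperature. This gives a four dimensional counterpart of the Kosterlitz--Thouless phase, in which conformal invariance holds without tuning any parameter. For the corresponding XY model we prove power law upper and lower bounds.

\begin{flushleft}
\textbf{Keywords:} bi-Laplacian Gaussian field, Villain model, conformal invariance, imaginary chaos
\end{flushleft}
\end{abstract}

\section{Introduction}\label{sec:intro}

The bi-Laplacian Gaussian field on $\R^4$ is log-correlated and conformally invariant, as the Gaussian free field is on $\R^2$ \cite{FGF}. In the plane, the free field describes entire phases of local lattice models, such as the rough phase of integer valued heights and the Kosterlitz--Thouless phase of rotators. Sun and Wu \cite{SW} obtained the bi-Laplacian field for $d\ge5$ by putting independent signs on the trees of the uniform spanning forest, and asked for discrete fields with this limit in the conformally invariant dimension $d=4$. Lawler, Sun and Wu \cite{LSW} gave one. Since the infinite volume forest is a single tree when $d=4$, their field is defined in a wired ball that grows with the scale, and is amplified by a logarithmic factor. In this paper we show that the four dimensional field also describes an entire phase of a local Gibbs model, as the free field does in the plane.

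Let $\LL=\{x\in\Z^4:\sum_i x_i\text{ is even}\}$ be the $D_4$ lattice, and let $\cW$ be the group of orthogonal maps preserving it. Let $\cA$ be the set of its $24$ nearest neighbour vectors $\pm e_i\pm e_j$, or any finite $\cW$-invariant subset of $\LL\setminus\{0\}$ containing them. Put $\lambda=\frac14\sum_{a\in\cA}|a|^2$, so that $\lambda=12$ in the nearest neighbour case. A \emph{bond} is a triple $(x,a,b)\in\LL\times\cA\times\cA$, and the second difference of a function $\theta$ on this bond is
\[
D\theta(x,a,b)=\theta(x+a+b)-\theta(x+a)-\theta(x+b)+\theta(x).
\]
For finite $\Lambda\subset\LL$, let $B(\Lambda)$ be the set of bonds that involve a site of $\Lambda$. The model is the probability measure on angles $\theta:\LL\to\R/2\pi\Z$, vanishing outside $\Lambda$, that is proportional to
\begin{equation}\label{eq:model}
\prod_{e\in B(\Lambda)}w_\beta(D\theta(e))\prod_{x\in\Lambda}d\theta(x),
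\qquad w_\beta(t)=\sum_{n\in\Z}e^{-\frac\beta2(t+2\pi n)^2}.
\end{equation}
As $\Lambda\uparrow\LL$ it converges to a Gibbs measure $\langle\cdot\rangle_\beta$ (Lemma \ref{lem:state}). For small $\beta$, correlations decay exponentially by Dobrushin's criterion.

Tile $\R^4$ by the translates of a fundamental parallelepiped of $\LL$, and write $[x]$ for the lattice point whose tile contains $x$. Given $\eta>0$, let $H$ be the bi-Laplacian Gaussian field with covariance $-\eta\log|x-y|$, and let $M$ be its renormalized exponential $e^{iH}$. Both are defined in Section \ref{sec:field}. Our main result is the following.

\begin{theorem}\label{thm:main}
There is $\beta_0$ such that for every $\beta\ge\beta_0$ there are positive constants $(c_q)_{q\in\Z}$ and an exponent
\[
\eta=\eta(\beta)=\frac{1+O(e^{-c\beta})}{4\pi^2\lambda^2\beta}
\]
with the following properties.
\begin{enumerate}[(i)]
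\item For integers $q_1,\dots,q_k$ with sum zero, locally uniformly in distinct $x_1,\dots,x_k\in\R^4$,
\begin{equation}\label{eq:main}
\lim_{N\to\infty}N^{\frac\eta2\sum_jq_j^2}\Big\langle\prod_je^{iq_j\theta([Nx_j])}\Big\rangle_\beta=\prod_jc_{q_j}\prod_{i<j}|x_i-x_j|^{\eta q_iq_j}.
\end{equation}
If the sum is not zero, the correlation vanishes. Moreover $c_{-q}=c_q$, so that $\langle\cos(\theta(0)-\theta(x))\rangle_\beta\sim c_1^2|x|^{-\eta}$.
\item There is a random function $h:\LL\to\R$ with stationary increments such that $h$ mod $2\pi$ has law $\langle\cdot\rangle_\beta$, and such that
\[
h_N(x)=h([Nx]),\qquad M_N(x)=c_1^{-1}N^{\eta/2}e^{ih([Nx])}
\]
converge jointly to $(H,M)$. That is, finitely many variables $(h_N,f_i)$, $(M_N,\varphi_j)$, with $f_i,\varphi_j\in C_0^\infty(\R^4)$ and $\int f_i=0$, converge jointly in distribution to $(H,f_i)$, $(M,\varphi_j)$.
\end{enumerate}
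\end{theorem}

A M\"obius map $\psi$ satisfies $|\psi(x)-\psi(y)|^2=|\psi'(x)||\psi'(y)||x-y|^2$. It therefore multiplies the right side of \eqref{eq:main} by $\prod_j|\psi'(x_j)|^{-\eta q_j^2/2}$. Thus the spin field has a conformally covariant limit of dimension $\eta/2$. This limit is not Gaussian, since its four point function violates Wick's formula. Note also that $h_N$ needs no normalization.

The XY model $\langle\cdot\rangle^{XY}_\beta$ is obtained by replacing $w_\beta(t)$ by $e^{\beta\cos t}$ in \eqref{eq:model}. Its infinite volume limit exists by Ginibre's inequality \cite{Gin}. We do not obtain its scaling limit, but we show that it also has a power law phase.

\begin{theorem}\label{thm:xy}
For every $\delta>0$ and all sufficiently large $\beta$, there are $c,C>0$ such that
\[
c|x|^{-\delta}\le\langle\cos(\theta(0)-\theta(x))\rangle^{XY}_\beta\le C|x|^{-c},\qquad x\in\LL\setminus\{0\}.
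\]
\end{theorem}

For planar rotators, the power law bounds are due to McBryan and Spencer \cite{MS} and to Fr\"ohlich and Spencer \cite{FS81}. Sharper results, including convergence of the spins to imaginary chaos, are recent \cite{PW,OAI}. In four dimensions, the bi-Laplacian field is known to arise from the Gaussian membrane model \cite{CDH19} and from odometers of divisible sandpiles \cite{CHR,BP}, besides \cite{LSW}. The first candidate for a Kosterlitz--Thouless phase would be the integer valued membrane model, but Cipriani, Dan and Hazra \cite{CDH26} proved that it is localized at every temperature.

Interactions like \eqref{eq:model} are invariant under the addition of affine functions, and are known in physics as dipole conserving. Spin wave theory singles out $d=4$ as their marginal dimension \cite{SLN}; see also \cite{DTZ} for a field theoretic proposal of a transition in $d=4$, and \cite{WCYY} for the planar model. The rigorous results we know of are Mermin--Wagner theorems \cite{KS,FSW}, which exclude long range order for $d\le4$. As far as we know, neither a power law lower bound nor a scaling limit had been proved.

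The proof starts by writing the phase as a Gaussian membrane plus the field of a gas of defects. A sine-Gordon transformation and a cluster expansion turn the gas into a small perturbation of a Gaussian measure. For the usual Villain model in $d\ge3$ this is the route of \cite{FS82,Bau,DW}. The defects change the exponent, so their effect has to be homogenized, with an error that is summable over scales. We do this with a Langevin dynamics that is a contraction in weighted $\ell^p$ spaces. The link with homogenization goes back to Naddaf and Spencer \cite{NS}. The use of dynamics, Calder\'on--Zygmund estimates and third derivative bounds for charge correlations is due to Conlon and his coauthors \cite{CS,CF,CD}. Homogenization produces a quartic form in place of $|k|^4$. We work on $\LL$ because its only invariant quartic form is $|k|^4$, up to a factor, a fact used in lattice field theory by Neuberger \cite{Neu}.

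Section \ref{sec:prelim} defines the limiting fields and the defect gas. Section \ref{sec:char} splits the logarithm of the characteristic functional of $h$ into a quadratic part and a remainder. Section \ref{sec:second} finds the asymptotics of the quadratic part, and Section \ref{sec:higher} completes the proof of Theorem \ref{thm:main}. Theorem \ref{thm:xy} is proved in Section \ref{sec:xy}, and Section \ref{sec:further} lists open problems.

\section{Preliminary}\label{sec:prelim}

\subsection{Bi-Laplacian Gaussian field and its exponential}\label{sec:field}

We only need $0<\eta\le1$.

\begin{definition}
The field $H$ is the centred Gaussian generalized function on $\R^4$, modulo constants, such that
\[
\Var[(H,f)]=-\eta\iint f(x)f(y)\log|x-y|\,dx\,dy\qquad\text{whenever }\int f=0.
\]
Fix a smooth mollifier $\rho$, and choose the additive constant by making $(H,\rho)$ an independent uniform variable in $[0,2\pi)$. Then $M=\lim_{\delta\to0}c_\rho\delta^{-\eta/2}e^{iH*\rho_\delta}$, where $c_\rho$ is chosen so that $\E[M(x)\overline{M(y)}]=|x-y|^{-\eta}$.
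\end{definition}

Since $\Delta^2\log|x|=-8\pi^2\delta_0$, the field $\Delta H$ is a multiple of white noise. After integration against a test function, the limit defining $M$ exists in every $L^p$, $p<\infty$ \cite{JSW}. Write $M^{1}=M$ and $M^{-1}=\overline M$. For signs $q_j$ and $\int f=0$, a Gaussian computation gives
\begin{equation}\label{eq:limitmoments}
\E\Big[e^{i(H,f)}\prod_j(M^{q_j},\varphi_j)\Big]=\mathbf 1_{\sum q_j=0}\int W_f(q,x)\prod_j\varphi_j(x_j)\,dx_j,
\end{equation}
where
\[
\frac{\log W_f(q,x)}{\eta}=\frac12\iint f(y)f(z)\log|y-z|\,dy\,dz+\sum_jq_j\int f(y)\log|y-x_j|\,dy+\sum_{i<j}q_iq_j\log|x_i-x_j|.
\]
The following bounds are of a standard kind, see \cite{LRV,JSW}.

\begin{lemma}\label{lem:coulomb}
Let $\delta\ge0$ and $d(x,y)=\delta+|x-y|$. Then
\begin{equation}\label{eq:matching}
\bigg(\frac{\prod_{i<j\le k}d(x_i,x_j)d(y_i,y_j)}{\prod_{i,j\le k}d(x_i,y_j)}\bigg)^\eta\le C_k\sum_{\pi\in S_k}\prod_i|x_i-y_{\pi(i)}|^{-\eta}.
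\end{equation}
Moreover $\E|(M,\varphi)|^{2k}\le C_\varphi^k\,k!$.
\end{lemma}

\begin{proof}
Let $(x,y)$ be the closest of the pairs $(x_i,y_j)$. Then $d(x_i,x)\le2d(x_i,y)$ and $d(y_j,y)\le2d(y_j,x)$. Removing this pair and using induction proves \eqref{eq:matching}.

Up to an additive constant, $\log|x|$ is the average of $\log|\Pi x|$ over the orthogonal projections $\Pi$ onto planes. Identify each plane with $\mathbb C$. By Jensen's inequality and Cauchy's determinant formula, the left side of \eqref{eq:matching} with $\delta=0$ is at most $C^k$ times the average of
\[
\Big|\det\Big(\frac1{\Pi x_i-\Pi y_j}\Big)\Big|^\eta\le\sum_{\pi\in S_k}\prod_i|\Pi(x_i-y_{\pi(i)})|^{-\eta}.
\]
Each factor is locally integrable, uniformly in $\Pi$. This gives the moment bound.
\end{proof}

\subsection{Operators on the lattice}

Until the end of Section \ref{sec:char}, the constants $c,C$ depend only on $\cA$. A \emph{$j$-form} is a function from $\LL$ to the $j$-th exterior power of $\R^{\cA\times\cA}$. Thus $1$-forms are functions on bonds. The components $D_s$, $s\in\cA\times\cA$, of $D$ commute, so the operator $\dd=D\wedge{}$ satisfies $\dd^2=0$. It equals $D$ on $0$-forms, and
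\[
(\dd n)_{s,s'}=D_sn_{s'}-D_{s'}n_s
\]
on $1$-forms. It has finite range and commutes with translations and with the natural action of $\cW$. A form $m$ is \emph{closed} if $\dd m=0$. An \emph{integer form} is a form with integer coefficients and finite support.

\begin{lemma}\label{lem:primitive}
Every closed integer $1$-form is $D$ of an integer $0$-form. Every closed integer $2$-form $m$, with support of diameter $\ell$, equals $\dd n$ for an integer $1$-form $n$ that is supported within distance $C(1+\ell)$ of the support of $m$ and satisfies $\|n\|_1\le e^{C(1+\ell)}\|m\|_1$.
\end{lemma}

\begin{proof}
The set $\cA$ contains the basis $e_1-e_2$, $e_2-e_3$, $e_3-e_4$, $e_3+e_4$ of $\LL$. Let $z_1,\dots,z_4$ be the corresponding shifts, and put $t_i=z_i-1$. The integer forms are the Koszul complex of the sequence $(D_s)$ over $\Z[z_1^{\pm1},\dots,z_4^{\pm1}]$. The ten products $t_it_j$ occur among the $D_s$, and generate an ideal that contains all the $D_s$. Elementary row operations therefore turn $(D_s)$ into a sequence consisting of these ten monomials and zeros. The induced isomorphism of complexes and its inverse have finite range, so it suffices to treat the new sequence.

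After a translation we may work over the polynomial ring $\Z[t_1,\dots,t_4]$, and $m$ has degree at most $C(1+\ell)$. If an ideal contains a regular sequence of length $r$, the Koszul cohomology of its generators vanishes in degrees less than $r$ \cite[Chapter 17]{Eis}. Our ideal contains $t_1^2,\dots,t_4^2$, so the complex is exact in degrees $1$ and $2$.

Give the $s$-th exterior generator the multidegree opposite to that of the $s$-th monomial, or zero if that entry vanishes. Then $\dd$ preserves the $\Z^4$-grading. Each homogeneous piece is a complex of free abelian groups of bounded rank, with matrix entries $0,\pm1$. Only finitely many such complexes exist. So each homogeneous part of $m$ has a primitive whose coefficients are larger by at most a constant factor in $\ell^1$, and whose polynomial degree is larger by at most a constant. Passing between the variables $t_i$ and $z_i$ costs a factor $e^{C(1+\ell)}$ in the $\ell^1$ norm.
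\end{proof}

We write $\hat T(k)$ for the Fourier multiplier of a convolution operator $T$, and $\int dk$ for the normalized Haar integral on the dual torus. The function $|\hat D(k)|=\sum_{a\in\cA}|e^{ia\cdot k}-1|^2$ vanishes only at $k=0$, and
\begin{equation}\label{eq:symbol}
\hat D_{(a,b)}(k)=-(a\cdot k)(b\cdot k)+O(|k|^3),\qquad|\hat D(k)|=\lambda|k|^2+O(|k|^4).
\end{equation}
Let $P$ be the orthogonal projection onto the closure of the range of $D$ in $\ell^2$, so that $\hat P=\hat D\hat D^*/|\hat D|^2$. Let $P^\perp=1-P$. By Lagrange's identity, $\dd^*\dd$ has multiplier $|\hat D|^2\hat P^\perp$ on $1$-forms. Put $\kappa=1/(2\max|\hat D|^2)$ and define $\Gamma$ by $\hat\Gamma=(1-\kappa|\hat D|^2)\hat P^\perp$. Then $0\le\Gamma\le1$ and
\begin{equation}\label{eq:split}
\|P^\perp n\|_2^2=(n,\Gamma n)+\kappa\|\dd n\|_2^2.
\end{equation}

Fix a smooth radial function $\chi$ that equals $1$ on $\{|x|\le\frac12\}$ and $0$ on $\{|x|\ge1\}$. For an integer $r\ge1$, let $\Gamma_r$ have kernel $\chi(x/r)\Gamma(x)$, and let $\Gamma^r=\Gamma-\Gamma_r$. An \emph{$r$-weight} is a positive function $\omega$ with $|\log\omega(x)-\log\omega(z)|\le|x-z|/r$. The main example is $\omega_x=e^{-|\cdot-x|/r}$, which has $\|\omega_x\|_4\le Cr$. Finally, put $\cE v(x)=\sum_ze^{-2|x-z|}|v(z)|$.

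\begin{lemma}\label{lem:cz}
Let $\frac32\le p\le4$. The operators $\Gamma$ and $\Gamma^r$ have norm at most $C$ on $\ell^p$, and the kernel of $\Gamma^r$ has $\ell^2$ norm at most $Cr^{-2}$. For every $r$-weight $\omega$,
\[
\|\omega\,\Gamma_rv\|_p+\|\omega\,\cE v\|_p\le C\|\omega v\|_p.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:symbol}, $|\partial^\alpha\hat\Gamma(k)|\le C_\alpha|k|^{-|\alpha|}$ for all $\alpha$. By Mikhlin's theorem and the accompanying kernel estimate (see \cite{Gra}), $\Gamma$ is bounded on $\ell^p$ and $|\Gamma(x)|\le C(1+|x|)^{-4}$. This gives the bound on the kernel of $\Gamma^r$. Fourier inversion of $\chi$ writes $\Gamma_r$ as an integral of modulations of $\Gamma$, so $\Gamma_r$ is bounded on $\ell^p$ uniformly in $r$. The kernel of $\omega\Gamma_r\omega^{-1}-\Gamma_r$ is at most $Cr^{-1}(1+|x-z|)^{-3}\mathbf 1_{|x-z|\le r}$, which has bounded row and column sums. So does the kernel of $\omega\cE\omega^{-1}$.
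\end{proof}

\subsection{The defect gas}

Call a finitely supported function $f:\LL\to\R$ \emph{neutral} if $\sum f=0$. Define a $1$-form $K$, and the field $u_f$ of $f$, by
\[
\hat K=\beta^{-1/2}\hat D/|\hat D|^2,\qquad u_f=K*f.
\]
Since $\hat K\in L^{3/2}$, the Hausdorff--Young inequality gives $K\in\ell^3$. If $f$ is neutral, then $u_f\in\ell^2$, $Pu_f=u_f$ and $D^*u_f=\beta^{-1/2}f$.

Call two sites adjacent if their distance is at most twice the range of $\dd$. A \emph{defect} is a nonzero closed integer $2$-form with connected support. The restrictions of a closed integer $2$-form to the components of its support are closed. So it is, in a unique way, a sum of defects with mutually non-adjacent supports.

For each defect $\gamma$ choose a primitive $n_\gamma$ by Lemma \ref{lem:primitive}. The group generated by translations and $\gamma\mapsto-\gamma$ acts freely on defects, so we can make the choice commute with this group. For a \emph{mark} $g\in\cW$, the form $n_{\gamma,g}=g^{-1}n_{g\gamma}$ is another primitive of $\gamma$.

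\begin{definition}\label{def:hL}
Sample a closed integer $2$-form $m=\dd n$ supported in $\{|x|\le L\}$, with probability proportional to $\exp(-2\pi^2\beta\|P^\perp n\|_2^2)$. Give its defects independent uniform marks, and put $\nu=2\pi\sqrt\beta\sum n_{\gamma,g}$. Let $\zeta$ be an independent standard white noise on the bonds. Define $h^L$ by
\[
(h^L,f)=(\zeta-\nu,u_f)\qquad\text{for neutral }f,
\]
with $h^L(0)$ independent and uniform in $[0,2\pi)$.
\end{definition}

The weight depends only on $m$ by Lemma \ref{lem:primitive}, and is summable by \eqref{eq:split}. The marks make the construction invariant under $\cW$.

\begin{lemma}\label{lem:state}
The measures \eqref{eq:model} converge as $\Lambda\uparrow\LL$. The law of $h^L$ mod $2\pi$ converges to the same limit as $L\to\infty$.
\end{lemma}

\begin{proof}
We use an inequality of Regev and Stephens-Davidowitz \cite{RS}. For a discrete subgroup $\cG$ of a Euclidean space, let $\E_\cG$ refer to the law on $\cG$ proportional to $e^{-\beta|t|^2/2}$. Then
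\begin{equation}\label{eq:rs}
\E_\cG\cos(\sigma,t)\ge\E_{\cG'}\cos(\sigma,t)\qquad\text{if }\cG\subset\cG'.
\end{equation}
Here is the short proof. For independent samples $t,t'$ from $\cG'$, the covariance of $\cos(\sigma,t)$ and $\cos(\sigma',t)$ is $2\E[\psi(t+t')\psi(t-t')]$, where $\psi(s)=\sin\frac{(\sigma,s)}2\sin\frac{(\sigma',s)}2$. Given their common class modulo $2\cG'$, the variables $t+t'$ and $t-t'$ are i.i.d. So the covariance is nonnegative. Averaging over the characters $\sigma'$ of $\cG'/\cG$ gives \eqref{eq:rs}.

Fix an integer $0$-form $q$. For a finite $\Lambda$ containing its support and a finitely generated group $\cN$ of integer $1$-forms, sample $t=D\theta+2\pi n$ from the group $D\R^\Lambda+2\pi\cN$, with density proportional to $e^{-\beta\|t\|_2^2/2}$ with respect to Haar measure. Let $T(\Lambda,\cN)=\E e^{i(q,\theta)}$. The operator $D_{(a,a)}$ is triangular with unit diagonal, so $D^*\sigma=q$ has an integer solution on any given finite set. Hence $e^{i(q,\theta)}=e^{i(\sigma,t)}$ is a function of $t$. Replace $\R$ by $\frac{2\pi}j\Z$, apply \eqref{eq:rs}, and let $j\to\infty$. We get
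\[
T(\Lambda,\cN)\ge T(\Lambda',\cN')\qquad\text{if }\Lambda\subset\Lambda'\text{ and }\cN\subset\cN'+D\Z^{\Lambda'}.
\]
The expectation of $e^{i(q,\theta)}$ under \eqref{eq:model} is $T(\Lambda,\Z^{B(\Lambda)})$. It therefore decreases to the infimum of $T$ over all pairs $(\Lambda,\cN)$. This proves the first claim.

Let $\cN_L$ be generated by primitives of a basis of the group of closed integer $2$-forms supported in $\{|x|\le L\}$. By Lemma \ref{lem:primitive}, any $\cN$ lies in $\cN_L+D\Z^{\Lambda'}$ if first $L$ and then $\Lambda'$ are large. Thus $\lim_L\lim_\Lambda T(\Lambda,\cN_L)$ is the same infimum. Let $P_\Lambda$ be the projection onto $D\R^\Lambda$, and let $u^\Lambda\in D\R^\Lambda$ solve $D^*u^\Lambda=\beta^{-1/2}q$ on $\Lambda$. Integrating over $\theta$ gives
\[
T(\Lambda,\cN_L)=e^{-\frac12\|u^\Lambda\|_2^2}\,\frac{\sum_{n\in\cN_L}e^{-2\pi^2\beta\|n-P_\Lambda n\|_2^2}\,e^{-2\pi i\sqrt\beta(u^\Lambda,n)}}{\sum_{n\in\cN_L}e^{-2\pi^2\beta\|n-P_\Lambda n\|_2^2}}.
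\]
If $q$ is neutral, then $u^\Lambda=P_\Lambda u_q\to u_q$, because $P_\Lambda\uparrow P$. Also $\sqrt\beta(u_q,n)$ mod $1$ depends only on $\dd n$. By dominated convergence the limit in $\Lambda$ is $\E e^{i(q,h^L)}$. If $q$ is not neutral, then $D^*u=q$ has no solution in $\ell^2$, because $|k|^{-2}\notin L^2$. Hence $\|u^\Lambda\|_2\to\infty$, and the limit is $0=\E e^{i(q,h^L)}$.
\end{proof}

\section{Characteristic functional}\label{sec:char}

From now on $\beta$ is large. The number $\varepsilon=e^{-c\beta}$ is fixed in \eqref{eq:V} below. For a real $1$-form $u\in\ell^2$, let
\[
F_L(u)=\log\E e^{i(u,\nu)},
\]
with $\nu$ as in Definition \ref{def:hL}. We will see that the expectation is positive. The next lemma is the main step of the paper.

\begin{lemma}\label{lem:key}
There are a symmetric convolution operator $A$ of norm at most $C\varepsilon$ on $\ell^2$, and an even function $R:\ell^3\to\R$ with $R(0)=0$, such that
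\[
F(u):=\lim_{L\to\infty}F_L(u)=\tfrac12(u,Au)+R(u),\qquad u\in\ell^2.
\]
Both are invariant under translations and $\cW$, and the following hold.
\begin{enumerate}[(a)]
\item $|R(u)-R(v)|\le C(\|u\|_3+\|v\|_3)^2\|u-v\|_3$.
\item For $u_1,\dots,u_k\in\ell^3$, we have $R(\sum_ju_j(\cdot-x_j))\to\sum_jR(u_j)$ as $\min_{i\ne j}|x_i-x_j|\to\infty$.
\item For each $r$ there is a real convolution operator $A_r$ such that $\|\omega A_rv\|_2\le C\varepsilon\|\omega v\|_2$ for all $r$-weights $\omega$, and
\[
\|\hat A-\hat A_r(1+\hat\Gamma^r\hat A)\|_{L^\infty}\le Cr^{-1/2}.
\]
\end{enumerate}
\end{lemma}

We first draw the consequence that we need. By L\'evy's continuity theorem, $h^L$ converges in law to a field $h$ with stationary increments. By Lemma \ref{lem:state}, $h$ mod $2\pi$ has law $\langle\cdot\rangle_\beta$. Put
\[
G(k)=\hat K(k)^*(1-\hat A(k))\hat K(k),\qquad\Phi(x)=\int(1-\cos k\cdot x)\,G(k)\,dk.
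\]
For neutral $f$ we have $\log\E e^{i(h,f)}=-\frac12\|u_f\|_2^2+F(u_f)$, that is,
\begin{equation}\label{eq:master}
\E e^{i(h,f)}=\exp\Big(\frac12\sum_{x,y}f(x)f(y)\Phi(x-y)+R(K*f)\Big).
\end{equation}
The rest of this section proves Lemma \ref{lem:key}.

\subsection{Cluster expansion}

Let $\xi$ be a centred Gaussian $1$-form with covariance $\Gamma$. For a real $1$-form $y$, let $Z_L(y)$ be the partition function of marked defects supported in $\{|x|\le L\}$, with non-adjacent supports and with activities
\[
|\cW|^{-1}\exp\big(-2\pi^2\kappa\beta\|\gamma\|_2^2+2\pi i\sqrt\beta\,(y,n_{\gamma,g})\big).
\]
By \eqref{eq:split}, $\E e^{i(u,\nu)}=\E Z_L(\xi+u)/\E Z_L(\xi)$.

The activities have modulus at most $e^{-c\beta\|\gamma\|_1}$, and at most $C^j$ defects with $\|\gamma\|_1=j$ contain a given site. So the Koteck\'y--Preiss condition \cite{KP} holds for large $\beta$, uniformly in $y$. It gives $Z_L=e^{V_L}$, where
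\[
V_L(y)=\sum_{\cC\text{ in }\{|x|\le L\}}z(\cC)\,e^{i(y,\nu_\cC)},\qquad\sum_{\cC\ni x}|z(\cC)|\,e^{c\beta\|\cC\|}\le C\quad\text{for every site }x.
\]
Here a cluster $\cC$ is a finite multiset of marked defects with connected union of supports, $\|\cC\|=\sum\|\gamma\|_1$, and $\nu_\cC=2\pi\sqrt\beta\sum n_{\gamma,g}$. The real coefficients $z(\cC)$ do not depend on $y$ or $L$, and are invariant under translations and under $\cC\mapsto-\cC$. Hence $V_L$ is real and even. It depends on finitely many coordinates of $y$, and
\begin{equation}\label{eq:FL}
F_L(u)=\log\E e^{V_L(\xi+u)}-\log\E e^{V_L(\xi)}.
\end{equation}

By Lemma \ref{lem:primitive}, $\|\nu_\cC\|_1\le\sqrt\beta\,e^{C\|\cC\|}$, and $\nu_\cC$ is supported within distance $C\|\cC\|$ of any site of $\cC$. We may therefore differentiate the series three times. With $\varepsilon=e^{-c\beta}$ for a smaller $c$, the gradient $V_L'$ and the Hessian $V_L''$ satisfy, at every site, for all $y$ and all bounded $v$,
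\begin{equation}\label{eq:V}
|V_L'(y)|\le\varepsilon,\qquad|V_L''(y)v|\le\varepsilon\,\cE v,\qquad|V_L'(y+v)-V_L'(y)-V_L''(y)v|\le\varepsilon(\cE v)^2.
\end{equation}
The differentiated series also converge for $L=\infty$. They define $V'$ and $V''$, which satisfy \eqref{eq:V}. The map $V'$ is odd and commutes with translations. At each site, $V_L'(y)\to V'(y)$ uniformly in $y$.

\subsection{Langevin dynamics}

Let $(X_t)_{t\in\R}$ be the stationary Ornstein--Uhlenbeck process of $1$-forms with covariance $e^{-|t-s|}\Gamma$. Write $(SY)_t=\int_0^\infty e^{-s}Y_{t-s}\,ds$. For a bounded deterministic $1$-form $v$, consider the equation
\begin{equation}\label{eq:trunc}
y=X+v+S\Gamma_rV'(y).
\end{equation}
By Lemma \ref{lem:cz} and \eqref{eq:V}, the map $y\mapsto S\Gamma_rV'(y)$ contracts differences by a factor $C\varepsilon\le\frac12$ in each of the norms $\sup_t\|\omega\,\cdot\|_p$, where $\omega$ is an $r$-weight and $\frac32\le p\le4$. Taking $\omega=\omega_0$, we see that for each realization of $X$ there is a unique solution $y^v$ with $y^v-X$ bounded. Put
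\[
J_r(v)=\E V'(y^v_0).
\]
This map is odd and commutes with translations.

\begin{lemma}\label{lem:trunc}
For every $r$-weight $\omega$ and $\frac32\le p\le4$,
\begin{equation}\label{eq:lip}
\|\omega(J_r(v)-J_r(v'))\|_p\le C\varepsilon\|\omega(v-v')\|_p.
\end{equation}
There is a convolution operator $A_r$ that obeys the same bounds and satisfies
\begin{equation}\label{eq:taylor}
\|J_r(v)-A_rv\|_p\le C\varepsilon\|v\|_{2p}^2,\qquad v\in\ell^2,\quad p\in\{\tfrac32,2\}.
\end{equation}
\end{lemma}

\begin{proof}
Comparing the Picard iterations gives $\sup_t\|\omega(y_t^v-y_t^{v'})\|_p\le2\|\omega(v-v')\|_p$, and \eqref{eq:lip} follows. Let $U_t=V''(y^0_t)$, let $Y=\sum_{j\ge0}(S\Gamma_rU)^jv$, and put $A_rv=\E[U_0Y_0]$. The series converges geometrically in each of the norms above, which gives the bounds on $A_r$. The difference $Y'=y^v-y^0-Y$ solves
\[
Y'=S\Gamma_r(UY'+Y''),\qquad Y''=V'(y^v)-V'(y^0)-U(y^v-y^0).
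\]
By \eqref{eq:V}, $\sup_t\|Y_t''\|_p\le C\varepsilon\|v\|_{2p}^2$. Summing the Neumann series gives the same bound for $Y'$. Since $J_r(v)-A_rv=\E[U_0Y_0'+Y_0'']$, this proves \eqref{eq:taylor}.
\end{proof}

We now compare $J_r$ with the gradient $F_L'$. The point is that the long range part $\Gamma^r$ of the interaction averages out, and acts only through the mean of $V_L'$.

\begin{lemma}\label{lem:local}
For $u\in\ell^2$ we have $\|F_L'(u)\|_2\le C\|u\|_2$. For all $x$ and $r$,
\begin{equation}\label{eq:local}
\limsup_{L\to\infty}\big|F_L'(u)(x)-J_r\big(u+\Gamma^rF_L'(u)\big)(x)\big|\le C/r.
\end{equation}
\end{lemma}

\begin{proof}
Let $I$ be a finite set of bonds that determines $V_L$, and let $\Gamma_I$ be the corresponding submatrix of $\Gamma$. Let $\mu$ be the law of $u+\Gamma_I^{1/2}w$ on $\R^I$, where $w$ has density proportional to $\exp(-\frac12|w|^2+V_L(u+\Gamma_I^{1/2}w))$. By \eqref{eq:FL},
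\[
F_L'(u)=\E_\mu V_L',\qquad F_L''(u)=\E_\mu V_L''+\Cov_\mu(V_L').
\]
The potential of $w$ has Hessian at least $\frac12$. The Brascamp--Lieb inequality \cite{BL} thus gives $\Var\psi\le2\E|\nabla\psi|^2$ for functions $\psi$ of $w$. For $\phi\in\ell^2$, the centred function $\psi=(\phi,V_L'-F_L'(u))$ is $C\|\phi\|_2$-Lipschitz in $w$. Applying the inequality to $\psi$ and then to $\psi^2$, we get
\begin{equation}\label{eq:conc}
\E_\mu(\phi,V_L'-F_L'(u))^4\le C\|\phi\|_2^4.
\end{equation}
In particular $F_L''$ has norm at most $C$ on $\ell^2$. Since $F_L'(0)=0$, the first claim follows.

By contraction in $\sup_t\|\cdot\|_2$, the equation $y=X+u+S\Gamma V_L'(y)$ has a unique solution with $y-X$ bounded in $\ell^2$, and this solution is stationary in time. On $I$ it solves
\[
dy=\big(u-y+\Gamma_IV_L'(y)\big)dt+(2\Gamma_I)^{1/2}dB.
\]
This is the image of the Langevin equation of $w$, so $y_t$ restricted to $I$ has law $\mu$. Put $v=u+\Gamma^rF_L'(u)$. Then $y=X+v+S\Gamma_rV'(y)+Y$, where
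\[
Y=S\Gamma^r\big(V_L'(y)-F_L'(u)\big)+S\Gamma_r\big(V_L'(y)-V'(y)\big).
\]
By \eqref{eq:conc} and Lemma \ref{lem:cz}, the first term has $L^4$ norm at most $Cr^{-2}$ at every site and time. For fixed $r$, the second term is bounded, and at each site it tends to zero uniformly as $L\to\infty$. In the norm $\|Y\|_*=\sup_t(\E\|\omega_xY_t\|_4^4)^{1/4}$ we therefore have
\[
\|Y\|_*\le Cr^{-2}\|\omega_x\|_4+o(1)\le C/r+o(1).
\]
The difference $y-y^v$ is bounded, so subtracting \eqref{eq:trunc} gives $\|y-y^v\|_*\le2\|Y\|_*$. By \eqref{eq:V}, the value of $\E V_L'(y_0)-\E V'(y_0^v)$ at $x$ is then at most $C/r+o(1)$ in absolute value.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:key}]
By Cauchy--Schwarz, $\|\Gamma^rF_L'(u)\|_\infty\le Cr^{-2}\|u\|_2$. Using \eqref{eq:lip} with $p=4$ and $\omega=\omega_x$, we deduce from \eqref{eq:local} that
\begin{equation}\label{eq:cauchy}
\limsup_{L\to\infty}|F_L'(u)(x)-J_r(u)(x)|\le C(1+\|u\|_2)/r.
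\end{equation}
So $F_L'(u)$, as $L\to\infty$, and $J_r(u)$, as $r\to\infty$, converge to a common limit $J(u)$, pointwise and weakly in $\ell^2$. Integrating along segments, we see that $F=\lim F_L$ exists and
\[
F(u+v)-F(u)=\int_0^1(J(u+sv),v)\,ds.
\]
The function $F$ inherits evenness and $\cW$-invariance from $F_L$, and translation invariance from $J_r$. Let $A$ be a weak limit point of the operators $A_r$. By Lemma \ref{lem:trunc} and Fatou's lemma,
\begin{equation}\label{eq:J}
\|J(u)\|_4\le C\varepsilon\|u\|_4,\qquad\|J(u)-Au\|_p\le C\varepsilon\|u\|_{2p}^2\quad\text{for }p\in\{\tfrac32,2\}.
\end{equation}
Thus $A$ is the Hessian of $F$ at zero. In particular it is symmetric and $\cW$-invariant. The function $R(u)=F(u)-\frac12(u,Au)$ has gradient $J-A$. So \eqref{eq:J} with $p=\frac32$ gives (a), and $R$ extends to $\ell^3$ by continuity.

By (a), it suffices to prove (b) for finitely supported $u_j$. Let $\tilde u_j=u_j(\cdot-x_j)$ and $u=\sum_j\tilde u_j$. Then $F(u)=\sum_j\int_0^1(J(su),\tilde u_j)\,ds$. For $x$ in the support of $\tilde u_j$, \eqref{eq:cauchy} and \eqref{eq:lip} give
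\[
|J(su)(x)-J(s\tilde u_j)(x)|\le\frac Cr\Big(1+\sum_i\|u_i\|_2\Big)+C\|\omega_x(u-\tilde u_j)\|_4.
\]
Let the points separate, and then let $r\to\infty$. This shows that $F(u)\to\sum_jF(u_j)$. The same holds for $(u,Au)$, because the kernel of $A$ is in $\ell^2$. This proves (b).

Letting $L\to\infty$ in \eqref{eq:local}, with the help of \eqref{eq:lip}, gives $\|J(u)-J_r(u+\Gamma^rJ(u))\|_\infty\le C/r$. We linearize this using \eqref{eq:taylor} and \eqref{eq:J} with $p=2$. For the operator $T=A-A_r(1+\Gamma^rA)$ we get
\[
|(v,Tu)|\le Cr^{-1}\|v\|_1+C\|v\|_2\|u\|_4^2.
\]
By taking real and imaginary parts, this extends to complex $u$ and $v$. Let $\Lambda$ be a box in a basis of $\LL$, and let $\phi,\phi'$ be unit vectors. Choose $u(x)=r^{-1/2}e^{ik\cdot x}\mathbf 1_\Lambda(x)\phi$ and $v(x)=e^{ik\cdot x}\mathbf 1_\Lambda(x)\phi'$. The right side is at most $C|\Lambda|/r$. The left side is $r^{-1/2}|\Lambda|$ times the modulus of a Fej\'er mean of $(\phi',\hat T\phi)$ at $k$. So all Fej\'er means of $\hat T$ are bounded by $Cr^{-1/2}$, which proves (c).
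\end{proof}

\section{Second moment}\label{sec:second}

Since $R$ vanishes to third order at zero, \eqref{eq:master} shows that $\Var[h(x)-h(0)]=2\Phi(x)$. To get a pure power law we need this variance up to an error $o(1)$.

\begin{lemma}\label{lem:variance}
There are $b\in\R$ and $\eta=(1+O(\varepsilon))/(4\pi^2\lambda^2\beta)$ such that
\[
\Phi(x)=\eta\log|x|+b+o(1)\qquad\text{as }|x|\to\infty.
\]
\end{lemma}

\begin{proof}
The multiplier $\hat A$ need not have a limit at the origin, but we claim that $\Sigma=\hat A(1+\hat\Gamma\hat A)^{-1}$ does. Substitute $\Gamma^r=\Gamma-\Gamma_r$ in Lemma \ref{lem:key}(c). This gives, almost everywhere,
\[
\Sigma=\Sigma_r+O(r^{-1/2}),\qquad\Sigma_r=(1+\hat A_r\hat\Gamma_r)^{-1}\hat A_r.
\]
The operators $A_r$ and $\Gamma_r$ are uniformly bounded on $\ell^2$ with the weights $e^{\rho\cdot x}$, $|\rho|\le1/r$. So their multipliers extend to bounded analytic functions on $\{|\operatorname{Im}k|<1/r\}$. By Cauchy's estimates, $\Sigma_r$ is $Cr$-Lipschitz. By continuity, $|\Sigma_r(0)-\Sigma_{r'}(0)|\le Cr^{-1/2}$ for $r'\ge r$. Hence $\Sigma_r(0)$ converges to a real matrix $\Sigma_\infty=O(\varepsilon)$, and $|\Sigma(k)-\Sigma_\infty|\le C(r^{-1/2}+r|k|)$. Choosing $r\approx|k|^{-2/3}$ yields
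\begin{equation}\label{eq:sigma}
\Sigma(k)=\Sigma_\infty+O(|k|^{1/3}).
\end{equation}

Next we express $G$ through $\Sigma$. Fix $k\ne0$ and put
\[
u=\hat D/|\hat D|^2,\qquad\sigma=(1+\hat\Gamma\hat A)u,\qquad B=\hat P+(1-\kappa|\hat D|^2)^{-1}\hat P^\perp-\Sigma.
\]
Then $\Sigma\sigma=\hat Au$ and $\hat D^*\sigma=1$. Moreover
\[
B\sigma=u+\hat P^\perp\hat Au-\hat Au=\hat P(1-\hat A)u=\beta G\,\hat D.
\]
It follows that $1/(\beta G)=\hat D^*B^{-1}\hat D$. By \eqref{eq:sigma}, $B=1-\Sigma_\infty+O(|k|^{1/3})$. Together with \eqref{eq:symbol}, this gives
\begin{equation}\label{eq:G}
G(k)=\frac{1+O(|k|^{1/3})}{\beta Q(k)},
\end{equation}
where $Q$ is the quadratic form of $(1-\Sigma_\infty)^{-1}$ evaluated at the vector $((a\cdot k)(a'\cdot k))_{a,a'\in\cA}$. So $Q$ is a homogeneous quartic polynomial, and $Q(k)=(1+O(\varepsilon))\lambda^2|k|^4$.

The function $G$ is $\cW$-invariant, and therefore so is $Q$. The group $\cW$ contains the signed permutations, which forces $Q(k)=\alpha|k|^4+\alpha'\sum_ik_i^4$. It also contains the reflection in the hyperplane orthogonal to $(1,1,1,1)$. This reflection sends $e_1$ to $\frac12(1,-1,-1,-1)$, so $\alpha'=0$.

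By \eqref{eq:G}, and since $G$ is bounded outside a neighbourhood of the origin, the function $G-\mathbf 1_{|k|<1}/(\alpha\beta|k|^4)$ is integrable. By the Riemann--Lebesgue lemma, its contribution to $\Phi(x)$ tends to a constant. The Lebesgue integral of $(1-\cos k\cdot x)|k|^{-4}$ over the unit ball is $2\pi^2\log|x|+\text{const}+o(1)$. Finally, $\LL$ has covolume $2$, so the normalized Haar measure is $2(2\pi)^{-4}$ times Lebesgue measure. The lemma follows with $\eta=1/(4\pi^2\alpha\beta)$.
\end{proof}

\begin{remark}\label{rmk:cubic}
The extra symmetry of $\LL$ was used only to show that $\alpha'=0$. On $\Z^4$ with $\cA=\{\pm e_i\}$, the same proof gives \eqref{eq:G} with $\alpha'=O(\varepsilon)$. We see no reason for $\alpha'$ to vanish there.
\end{remark}

\section{Higher moments}\label{sec:higher}

We now prove Theorem \ref{thm:main}. We may assume $\eta\le1$. Let
\[
\Phi_N(x,y)=\Phi([Nx]-[Ny])-\eta\log N-b.
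\]
By Lemma \ref{lem:variance}, $\Phi_N(x,y)\to\eta\log|x-y|$ locally uniformly off the diagonal, and
\begin{equation}\label{eq:PhiN}
\Phi_N(x,y)=\eta\log(N^{-1}+|x-y|)+O(1),\qquad\Phi_N(x,x)=-\eta\log N-b.
\end{equation}
Take a real $f\in C_0^\infty(\R^4)$ with $\int f=0$, integers $q_j$ with sum zero, and distinct points $x_j$. Let $\varrho=f\,dx+\sum_jq_j\delta_{x_j}$, and let $f_N(z)$ be the integral of $f$ over $\{x:[Nx]=z\}$. Since $\varrho$ has total mass zero, \eqref{eq:master} reads
\begin{equation}\label{eq:scaled}
\log\E e^{i\int h_N\,d\varrho}=\frac12\iint\Phi_N\,d\varrho\,d\varrho+R\Big(K*f_N+\sum_jq_jK(\cdot-[Nx_j])\Big).
\end{equation}
The functions $\hat f_N$ are uniformly bounded and tend to zero in $L^2$. Hence
\[
\|K*f_N\|_3\le C\|\hat K\hat f_N\|_{L^{3/2}}\to0.
\]
By Lemma \ref{lem:key}(a) and (b), the last term of \eqref{eq:scaled} is bounded uniformly in $N$ and the $x_j$, and converges to $\sum_jR(q_jK)$. In the double integral, the self-interactions of the point masses contribute $-\frac12(\eta\log N+b)\sum_jq_j^2$. By \eqref{eq:PhiN}, the other terms converge to $\log W_f(q,x)$. With
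\[
c_q=\exp\big(R(qK)-bq^2/2\big)=c_{-q},
\]
we conclude that, locally uniformly in distinct $x_j$,
\begin{equation}\label{eq:pointwise}
N^{\frac\eta2\sum_jq_j^2}\,\E\Big[e^{i(h_N,f)}\prod_je^{iq_jh_N(x_j)}\Big]\longrightarrow W_f(q,x)\prod_jc_{q_j}.
\end{equation}
If $\sum_jq_j\ne0$, the expectation vanishes, because $h(0)$ is uniform and independent of the increments. Taking $f=0$ proves (i).

For (ii), let all $q_j$ be $\pm1$ and let the $x_j$ range over a bounded set. By \eqref{eq:PhiN} and \eqref{eq:scaled}, the left side of \eqref{eq:pointwise} is at most a constant times $\prod_{i<j}(N^{-1}+|x_i-x_j|)^{\eta q_iq_j}$. By \eqref{eq:matching}, this has an integrable majorant that does not depend on $N$. So every mixed moment
\[
\E\Big[e^{i(h_N,f)}\prod_j(M_N^{q_j},\varphi_j)\Big],\qquad M_N^{1}=M_N,\quad M_N^{-1}=\overline{M_N},
\]
converges to \eqref{eq:limitmoments}. For complex $\varphi$, consider $\E[e^{i(h_N,f)}e^{i\operatorname{Re}(M_N,\varphi)}]$, and replace the second exponential by its Taylor polynomial of degree $2k-1$. The error is at most $\E|(M_N,\varphi)|^{2k}/(2k)!$. By Lemma \ref{lem:coulomb}, the limit of this bound as $N\to\infty$ is at most $C_\varphi^kk!/(2k)!$, which tends to zero as $k\to\infty$. The same bound holds for $(H,M)$. Thus the joint characteristic functions converge, and Theorem \ref{thm:main} is proved.\qed

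\section{The XY model}\label{sec:xy}

The lower bound in Theorem \ref{thm:xy} follows from Theorem \ref{thm:main} and the next lemma, applied with a fixed $\beta'\ge\beta_0$ such that $\eta(\beta')\le\delta$. The proof uses Ginibre's duplication of variables \cite{Gin}.

\begin{lemma}
Fix $\beta'>0$. For all large $\beta$ and all integer $0$-forms $q$, we have $\langle\cos(q,\theta)\rangle^{XY}_\beta\ge\langle\cos(q,\theta)\rangle_{\beta'}$.
\end{lemma}

\begin{proof}
We first show that $\Psi(s,t)=e^{\beta\cos(s-t)}w_{\beta'}(s+t)$ is a positive semidefinite kernel on the circle. The Fourier coefficients of $e^{\beta\cos t}$ are the Bessel functions $I_j=I_j(\beta)$. They form a log-concave sequence, being the convolution of a Poisson sequence with its reflection. Let
\[
\tau=\sup_j\log\frac{I_j^2}{I_{j-1}I_{j+1}}.
\]
For $j\ge0$, Poisson's integral formula says that $(2j-1)!!\,I_j=\frac{\beta^j}\pi\int_{-1}^1(1-s^2)^{j-1/2}e^{\beta s}ds$. This is log-convex in $j$, so $I_j^2/(I_{j-1}I_{j+1})\le(2j+1)/(2j-1)$ for $j\ge1$. Also $I_{-j}=I_j$, and $I_j/I_0\to1$ as $\beta\to\infty$ for fixed $j$. Hence $\tau\to0$ as $\beta\to\infty$.

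In the Fourier basis, $\Psi$ has the entry $I_j\hat w_{\beta'}(l)$ at position $(j+l,j-l)$, and vanishes between indices of different parity. Divide this entry by $(I_{j+l}I_{j-l})^{1/2}$. The result lies between $\hat w_{\beta'}(l)$ and $e^{\tau l^2/2}\hat w_{\beta'}(l)$. On each parity class, the normalized matrix is therefore the Toeplitz matrix with symbol $w_{\beta'}$, plus an error of norm at most $\sum_l\hat w_{\beta'}(l)(e^{\tau l^2/2}-1)$. The Toeplitz matrix is at least $\min w_{\beta'}>0$. The error tends to zero, since $\hat w_{\beta'}(l)$ is proportional to $e^{-l^2/2\beta'}$. So $\Psi$ is positive semidefinite for large $\beta$.

In a finite volume, let $\theta$ be the XY field and let $\theta'$ be an independent Villain field. The substitution $\theta=s-t$, $\theta'=s+t$ preserves Haar measure. It shows that $\E[\cos(q,\theta)-\cos(q,\theta')]$ is a positive multiple of
\[
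\iint\sin(q,s)\sin(q,t)\prod_{e\in B(\Lambda)}\Psi(Ds(e),Dt(e))\,ds\,dt.
\]
This is nonnegative, because a product of positive semidefinite kernels is positive semidefinite.
\end{proof}

The upper bound is the argument of McBryan and Spencer \cite{MS}. For a finitely supported real $\psi$, the contour shift $\theta\to\theta+i\psi$ gives
\[
\langle\cos(\theta(0)-\theta(x))\rangle_\beta^{XY}\le\exp\Big(\psi(x)-\psi(0)+\beta\sum_e(\cosh D\psi(e)-1)\Big).
\]
Take $\psi(z)=s\,\chi(z/|x|)\log\big(|x|/\sqrt{1+|z|^2}\big)$ with $0<s\le1$ and $|x|$ large. Then $|D\psi(z)|\le Cs(1+|z|)^{-2}$, and $D\psi(z)=0$ for $|z|\ge|x|+C$. The exponent is thus at most $(-s+C\beta s^2)\log|x|$. Choosing $s=1/(2C\beta)$ completes the proof of Theorem \ref{thm:xy}.\qed

\section{Further questions}\label{sec:further}

\begin{enumerate}
\item Does Theorem \ref{thm:main} hold for the XY model? Our proof uses the independence of the spin wave and the defects, which is special to the Villain weight.
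\item Does Theorem \ref{thm:main} hold throughout the interior of the phase without exponential decay? What is the nature of the transition?
\item On $\Z^4$ with $\cA=\{\pm e_i\}$, is the coefficient $\alpha'$ of Remark \ref{rmk:cubic} nonzero?
\end{enumerate}

\end{document}
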